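# Unimodality of level Hilbert functions: the complete classification by codimension and type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the pairs $(r,t)$ for which every level algebra of codimension $r$ and type $t$ has a unimodal Hilbert function, settling the five cases left open by Weiss. Over any field, Gorenstein algebras of codimension four are unimodal, and so are level algebras of codimension three and type at most four. Level algebras of codimension four and type two can have arbitrarily many peaks. The Gorenstein case is proved using a linear form with coefficients in the free skew field.

## 1. Introduction

Let $A=\bigoplus_{n=0}^jA_n$ be a standard graded Artinian algebra over a field $k$, with $A_j\ne0$ and Hilbert function $h_n=\dim_kA_n$. It is *level* if its socle is $A_j$. Then $r=h_1$ is its *codimension*, $t=h_j$ its *type*, and $j$ its *socle degree*. Level algebras of type one are the Gorenstein algebras. We call $A$ *unimodal* if $h$ never increases after a strict decrease.

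### Previous results

Level algebras of codimension at most two are unimodal by Macaulay's theorem. Gorenstein algebras of codimension three are unimodal by Stanley [St], who also found a non-unimodal Gorenstein algebra of codimension $13$. Bernstein and Iarrobino [BI] found one of codimension five. Zanello [Z1] found a non-unimodal level algebra of codimension three, and asked for the largest type up to which unimodality holds in that codimension.

Building on constructions of Iarrobino, Weiss [We, Propositions 9.1 and 9.5] proved that over an algebraically closed field of characteristic zero, non-unimodal level algebras exist when
$$r=3,\ t\ge5;\qquad r=4,\ t\ge3;\qquad r\ge5,\ t\ge1 .$$
His smallest example with $(r,t)=(3,5)$ has socle degree $63$. He left open the cases
$$(r,t)=(3,2),\ (3,3),\ (3,4),\ (4,1),\ (4,2).$$

To our knowledge all five have remained open. Zanello [Z3, Question 6] singles out $(3,2)$ and $(4,1)$ as among the most important. For $(4,1)$, work of Iarrobino–Srinivasan [IS], Migliore–Nagel–Zanello [MNZ] and Seo–Srinivasan [SS] gives unimodality in characteristic zero when the defining ideal contains a nonzero form of degree at most four. For *monomial* level algebras of codimension three, unimodality was known up to type three [BMMNZ, Bo].

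### New results

**Theorem A.** *Over any field, every standard graded Artinian Gorenstein algebra of codimension at most four is unimodal.*

**Theorem B.** *Let $A$ be a level algebra of codimension three, type $t$ and socle degree $j$, over any field.*

1. *If $t\le4$, then $A$ is unimodal. More precisely, $h_0,\dots,h_j$ is strictly increasing, then constant, then strictly decreasing, where the last two stretches may be absent.*
2. *If $t=5$ and $A$ is not unimodal, then $j\ge63$.*

Thus Weiss's codimension three example has the least possible type, and the least possible socle degree for that type.

**Theorem C.** *Let $k$ be infinite, $t\ge2$ and $m\ge2$. For every sufficiently large $j$ there is a level algebra of codimension four, type $t$ and socle degree $j$ with at least $m$ peaks. That is, there are degrees $d_0<d_1<\dots<d_{2m}$ with*
$$h_{d_0}<h_{d_1}>h_{d_2}<\dots<h_{d_{2m-1}}>h_{d_{2m}} .$$

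Together with the results quoted above, these theorems complete the classification.

**Corollary.** *Let $k$ be algebraically closed of characteristic zero. All level $k$-algebras of codimension $r$ and type $t$ are unimodal if and only if*
$$r\le2,\qquad\text{or}\qquad r=3\text{ and }t\le4,\qquad\text{or}\qquad (r,t)=(4,1).$$

We do not address the finer question of whether all Gorenstein Hilbert functions of codimension four are SI-sequences.

### Method

Gorenstein algebras of codimension four can fail the weak Lefschetz property, and the rank of a general linear form is hard to control. We use instead a linear form with noncommuting coefficients, whose rank is given by a formula of Fortin and Reutenauer [FR]. From a counterexample to Theorem A, this formula produces a quotient $P$ on which the form is injective below the top degree. Gorenstein duality bounds $P$ from above, restriction to a second linear form bounds it from below, and the two bounds conflict.

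We adapt three known ideas:

- Green's hyperplane restriction theorem [Gr];
- the extraction of common factors from maximal growth [Da, BGM];
- induction through the Gorenstein quotients $A/(0:f)$, as in [Z2, MNZ].

The versions we need are proved below.

**Conventions.** Extending the field preserves Hilbert functions and levelness, so we assume $k$ is infinite. Ideals and modules are graded and finitely generated. Put $n_+=\max(n,0)$ and
$$\rho(n)=\binom{n+2}{2}\ \ (n\ge0),\qquad \rho(n)=0\ \ (n<0).$$
Then $\rho(n)-\rho(n-1)=(n+1)_+$.

## 2. Polynomial rings over a division ring

Let $\mathbb D$ be a division ring containing $k$ in its centre. Polynomial variables are central, modules are left modules, and dimensions in this section are over $\mathbb D$.

**Lemma 2.1.** *Let $0\ne W\subseteq\mathbb D[u,v]_n$ be a subspace, and put $W_i=k[u,v]_iW$. Then $\dim W_1\ge\dim W+1$. If equality holds, then $\dim W_i\le\dim W+i$ for all $i\ge0$.*

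*Proof.* Choose $0\neq p\in W$ with the least order of vanishing along $u=0$. Then $vp\notin uW$, which proves the first claim.

For $i\ge1$, the map $W_i\oplus W_i\to W_{i+1}$, $(p,q)\mapsto up+vq$, is onto. Its kernel contains $(vp,-up)$ for every $p\in W_{i-1}$. Hence the differences $\dim W_{i+1}-\dim W_i$ are non-increasing. ∎

Let $V=kx+ky+kz$. For a $\mathbb D[x,y,z]$-module $B$, define
$$c_n(B)=\min_{0\ne L\in V}\dim(B/LB)_n .$$
We have $\mathbb D[x,y,z]/(L)\cong\mathbb D[u,v]$. So if $B$ is a quotient module of $\mathbb D[x,y,z]$, then $c_n(B)\le n+1$, and Lemma 2.1 gives
$$c_n(B)\le n\ \Longrightarrow\ c_{n+1}(B)\le c_n(B).\tag{1}$$

**Lemma 2.2.** *Given finitely many pairs $(B,n)$ and finitely many proper subspaces of $V$, some nonzero $L\in V$ attains all the minima $c_n(B)$ and lies in none of the subspaces.*

*Proof.* Let $\varphi,\psi$ be linear maps between two finite-dimensional $\mathbb D$-spaces. Then $\operatorname{rank}(\varphi+\lambda\psi)\ge\operatorname{rank}\varphi$ for all but finitely many $\lambda\in k$. Indeed, restricting the source and projecting the target reduces this to $\varphi=\mathrm{id}$, and eigenspaces of $\psi$ for distinct eigenvalues in $k$ are independent.

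Consequently, for $L,L'\in V$ and all but finitely many $\lambda$, the form $L+\lambda L'$ attains each of the given minima that $L$ or $L'$ attains. It also avoids each of the given subspaces that $L$ or $L'$ avoids. Induct on the number of conditions. ∎

The next lemma is Green's theorem in three variables, with his argument carried over to $\mathbb D$.

**Lemma 2.3.** *Let $B$ be a quotient module of $\mathbb D[x,y,z]$, and let $n,c\ge0$. If $c_n(B)\ge\min(c,n+1)$, then*
$$\dim B_n\ \ge\ \sum_{i=0}^n\min(c,i+1)\ =\ \sum_{i=0}^{c-1}(n+1-i)_+\ =\ \rho(n)-\rho(n-c).$$

*Proof.* We may assume $c=c_n(B)$. The case $n=0$ is clear, and we induct on $n$. Choose $L$ attaining $c_n(B)$ and put $B'=B/(0:_BL)$. Then
$$\dim B_n=c+\dim B'_{n-1}.$$

We have $c_n(B/LB)\le1$. Moreover $c_n(B/LB)=0$ if $c\le n$. In that case $B/LB$ is a quotient of $\mathbb D[u,v]$ with a nonzero relation of degree $n$, and some linear form in $k[u,v]$ does not divide this relation.

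Choose $L'$ attaining $c_n(B)$, $c_{n-1}(B')$ and $c_n(B/LB)$. Multiplication by $L$ maps $(B'/L'B')_{n-1}$ onto the kernel of
$$(B/L'B)_n\longrightarrow(B/(L,L')B)_n .$$
Hence $c_{n-1}(B')\ge c-c_n(B/LB)\ge\min(c,n)$. Apply the induction hypothesis to $B'$. ∎

## 3. Gorenstein algebras of codimension four

In this section $R=k[x,y,z,w]$. We also write $x_1,\dots,x_4$ for the variables.

### 3.1. A noncommutative linear form

Let $\mathbb D$ be the free skew field over $k$ on generators $\alpha_1,\dots,\alpha_4$ (see [Co]). Write $X_{\mathbb D}=\mathbb D\otimes_kX$. The only property of this division ring that we use is the following.

**Rank formula** (Fortin–Reutenauer [FR, Theorem 1]). *Let $\varphi_1,\dots,\varphi_4:X\to Y$ be linear maps of finite-dimensional $k$-spaces. The left $\mathbb D$-linear map*
$$X_{\mathbb D}\to Y_{\mathbb D},\qquad \delta\otimes\xi\mapsto\sum_i\delta\alpha_i\otimes\varphi_i(\xi),$$
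*has rank*
$$\min_{W\subseteq X}\Big(\dim_k X/W+\dim_k\sum_i\varphi_i(W)\Big).\tag{2}$$

Equivalently, the rank is the minimum of $\operatorname{codim}W+\operatorname{codim}W'$ over subspaces $W\subseteq X$ and $W'\subseteq Y^*$ with $\langle W',\varphi_iW\rangle=0$ for all $i$. This is the formulation by zero blocks in [FR]. It shows that the rank is unchanged when all the $\varphi_i$ are transposed.

For an $R$-module $M$, define
$$\ell:M_{\mathbb D}\to M_{\mathbb D},\qquad \ell(\delta\otimes m)=\sum_i\delta\alpha_i\otimes x_im .$$
This map has degree one, is left $\mathbb D$-linear, and commutes with the action of $R$. Put
$$B(M)=M_{\mathbb D}/\ell M_{\mathbb D},\qquad \beta_n(M)=\dim_{\mathbb D}B(M)_n .$$
The functor $B$ is right exact, and $B(M/JM)=B(M)/JB(M)$ for every ideal $J\subseteq R$.

On $R_{\mathbb D}=\mathbb D[x,y,z,w]$, the map $\ell$ is right multiplication by $\sum\alpha_ix_i$. Division with remainder in $w$ gives $B(R)\cong\mathbb D[x,y,z]$ as a $\mathbb D[x,y,z]$-module. So Section 2 applies to every $B(R/J)$.

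If some form in $R_1$ is injective from $M_{n-1}$ to $M_n$, then so is $\ell$, by (2). In that case $\beta_n(M)=\dim M_n-\dim M_{n-1}$. We record two consequences. First,
$$\beta_n(M)=0\ \text{ for }n\gg0,\quad\text{if $M$ has Krull dimension at most one.}\tag{3}$$
Second, if $g$ is a form and $0\ne L\in V$ does not divide $g$, then
$$\beta_n(R/(g,L))=\min(n+1,\deg g)\qquad(n\ge0).\tag{4}$$

**Lemma 3.1.** *Let $J\subseteq R$ be an ideal and $B=B(R/J)$. Suppose $c_n(B)=c_{n+1}(B)=e$ with $1\le e\le n$. Then there is a nonzero form $g\in R_e$ such that*
$$\dim(gB)_i\le\dim(gB)_{i-1}\qquad\text{for all }i\ge n.$$

*Proof.* Since $e\le n$, we have $J_n\ne0$. Let $g$ be the greatest common divisor of $J_n$. Write the ideal generated by $J_n$ as $gK$, where $K$ is the unit ideal or has height at least two.

No prime of height at most two contains $V$. By Lemma 2.2 we can therefore choose $L\in V$ attaining $c_n(B)$ and $c_{n+1}(B)$, with $L\nmid g$ and with $R/(K,L)$ of Krull dimension at most one.

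Let $S=B(R/(L))\cong\mathbb D[u,v]$. Let $E_i=(JS)_i$, which is the image of $(J_i)_{\mathbb D}$ in $S$. Then
$$\dim E_n=n+1-e>0,\qquad\dim E_{n+1}=n+2-e .$$
Lemma 2.1 gives $E_{n+1}=k[u,v]_1E_n$. Hence $R_1E_n=k[u,v]_1E_n$. Since $R$ is commutative, $R_iE_n=k[u,v]_iE_n$ for all $i$. Now $R_iE_n=(gKS)_{n+i}$, so the second part of Lemma 2.1 gives
$$\beta_i(R/(gK,L))\ge e\qquad(i\ge n).$$

Apply the functor $B$ to the exact sequence
$$(R/(K,L))(-\deg g)\xrightarrow{\ g\ }R/(gK,L)\longrightarrow R/(g,L)\longrightarrow0 .$$
By (3) and (4), $\beta_i(R/(gK,L))=\deg g$ for $i\gg0$. Thus $\deg g\ge e$. Conversely, since $\deg g\le n$,
$$e=\beta_n(R/(gK,L))\ge\beta_n(R/(g,L))=\deg g .$$
So $\deg g=e$.

The space $E_n=g\,(KS)_{n-e}$ has dimension $n+1-e=\dim S_{n-e}$. Therefore $(KS)_{n-e}=S_{n-e}$, and $B(R/K)/LB(R/K)=S/KS$ vanishes in all degrees at least $n-e$. Since $gK\subseteq J$, the module $gB$ is a quotient of $B(R/K)(-e)$. So $L$ maps $(gB)_{i-1}$ onto $(gB)_i$ for every $i\ge n$. ∎

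### 3.2. Proof of Theorem A

Let $A=R/I$ be Artinian Gorenstein of socle degree $j$. We allow $I$ to contain linear forms. The pairings $A_n\times A_{j-n}\to A_j\cong k$ are perfect, so $h$ is symmetric. It suffices to show that $h$ is non-decreasing in degrees at most $j/2$. We induct on $j$.

Suppose that $h_s>h_{s+1}$ for some $s$ with $2s+2\le j$. Put $s'=j-s\ge s+2$.

**Step 1. A minimal quotient.** The maps $x_i:A_{s'-1}\to A_{s'}$ are the transposes of the maps $x_i:A_s\to A_{s+1}$. So $\ell$ has the same rank in these two places, and
$$\beta_{s'}(A)-\beta_{s+1}(A)=h_{s'}-h_{s+1}=h_s-h_{s+1}>0 .$$
Choose a quotient $P=R/J$ of $A$ of least length subject to
$$\beta_{s'}(P)>\beta_{s+1}(P).\tag{5}$$
Write $p_n=\dim P_n$. Passing to a quotient cannot increase $\beta_{s+1}$. Hence minimality gives
$$\beta_{s'}(P/T)<\beta_{s'}(P)\quad\text{for every nonzero ideal }T\subseteq P.\tag{6}$$
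In particular every nonzero ideal of $P$ is nonzero in degree $s'$. So $P_{>s'}=0$, and $P$ has no socle below degree $s'$.

We claim that
$$\dim R_1W>\dim W\quad\text{for every nonzero subspace }W\subseteq P_{s'-1}.\tag{7}$$
Otherwise take a violating $W$ of least dimension. Every proper subspace $W'\subset W$ satisfies
$$\dim W/W'+\dim R_1W'\ \ge\ \dim W\ \ge\ \dim R_1W .$$
By (2), $\ell W_{\mathbb D}=(R_1W)_{\mathbb D}$. The ideal $T=W\oplus R_1W$ then has $\beta_{s'}(P/T)=\beta_{s'}(P)$, contradicting (6). This proves (7).

By (2) and (7), $\ell$ is injective on $(P_{s'-1})_{\mathbb D}$. It is then injective on $(P_n)_{\mathbb D}$ for every $n<s'$. Indeed, an element of the kernel is killed by $R_{s'-1-n}$. So are its coordinates with respect to a $k$-basis of $\mathbb D$, and these vanish because $P$ has no socle below degree $s'$. Consequently
$$\beta_n(P)=p_n-p_{n-1}\qquad(0\le n\le s').\tag{8}$$
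Injectivity and (7) also show that every nonzero ideal $T\subseteq P$ satisfies
$$\dim T_0\le\dim T_1\le\dots\le\dim T_{s'-1}<\dim T_{s'} .\tag{9}$$

**Step 2. An upper bound from duality.** Let $f\in J$ be a nonzero form of least degree $a$. Since $P\ne0$, we have $a\ge1$. We show that
$$p_s+p_{s'}\le\sum_{i=0}^{2a-1}\rho(s-i).\tag{10}$$

Put $\mathfrak a=J/I$ and $N=(0:_A\mathfrak a)$. By Gorenstein duality, $N_n=(\mathfrak a_{j-n})^\perp$ for every $n$. In particular $\dim N_s=p_{s'}$.

Let $T$ be the image of $N$ in $P$. Then
$$T_n=N_n/(N_n\cap N_{j-n}^\perp),$$
so $\dim T_n$ is the rank of the pairing $N_n\times N_{j-n}\to k$. Hence $\dim T_s=\dim T_{s'}$, and (9) forces $T=0$. Thus $N\subseteq\mathfrak a$.

Both $N_s$ and $X=fA_{s-a}$ lie in $\mathfrak a_s$, and $f$ kills $N_s$. Therefore
$$h_s-p_s\ \ge\ \dim(N_s+X)\ =\ p_{s'}+\dim X/(X\cap N_s)\ \ge\ p_{s'}+\dim f^2A_{s-a}.$$

The algebra $A/(0:f^2)$ is either zero or Gorenstein of socle degree $j-2a<j$. Its Hilbert function is $n\mapsto\dim f^2A_n$. Since $s-a\le(j-2a)/2$, the induction hypothesis gives
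$$\dim f^2A_{s-a}\ge\dim f^2A_{s-2a}.$$
Thus
$$p_s+p_{s'}\ \le\ h_s-\dim f^2A_{s-2a}\ =\ \dim(A/f^2A)_s\ \le\ \dim(R/(f^2))_s .$$
The last dimension is the right side of (10).

**Step 3. A lower bound from restriction.** We show that
$$p_s\ge\sum_{i=0}^{a-1}\rho(s-2i).\tag{11}$$

Put $B=B(P)$ and $c_n=c_n(B)$. For $0\le n<a$ we have $J_n=0$, so $c_n=n+1$. For $n\ge a$ we have $c_{n+1}\le c_n\le a$, by (4) and (1).

Also $c_n\ge1$ for $0\le n\le s+2$. Otherwise some $B/LB$ would vanish in all degrees at least $s+2$. Then $\dim B_i$ would be non-increasing for $i\ge s+1$, contradicting (5).

We claim that
$$a\le n\le s+1\ \text{ and }\ c_n<a\quad\Longrightarrow\quad c_n>c_{n+1}.\tag{12}$$
If not, then $c_n=c_{n+1}=e$ with $1\le e<a\le n$. Lemma 3.1 gives a nonzero form $g$ of degree $e$ with $\dim(gB)_{s'}\le\dim(gB)_{s+1}$. Since
$$\beta_i(P/gP)=\beta_i(P)-\dim(gB)_i,$$
the quotient $P/gP$ also satisfies (5). By minimality $g\in J$, which contradicts $e<a$. This proves (12).

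Descending induction from $c_{s+2}\ge1$ now gives
$$c_n\ge\min(n+1,\ a,\ s+3-n)\qquad(0\le n\le s+2).$$
By (8) and Lemma 2.3,
$$p_s=\sum_{n=0}^s\beta_n(P)\ \ge\ \sum_{n=0}^s\ \sum_{i=0}^{\min(a,\,s+3-n)-1}(n+1-i)_+\ \ge\ \sum_{i=0}^{a-1}\ \sum_{n=0}^{s-i}(n+1-i)_+ .$$
The last inner sum equals $\rho(s-2i)$, which proves (11).

**Step 4. Contradiction.** Applying (9) to $T=P$ gives $p_{s'}>p_s$. By (11) and the monotonicity of $\rho$,
$$p_s+p_{s'}\ >\ 2\sum_{i=0}^{a-1}\rho(s-2i)\ \ge\ \sum_{i=0}^{2a-1}\rho(s-i).$$
This contradicts (10). ∎

## 4. Level algebras of codimension three

In this section $R=k[x,y,z]$, and we use Section 2 with $\mathbb D=k$. We need two known facts, whose short proofs we include. For the first see [BS], and for the second see [Da, BGM].

**Lemma 4.1.** *Let $M$ be a module over a polynomial ring in $r$ variables, generated in degree zero. For $n\ge0$,*
$$(n+1)\dim M_{n+1}\le(n+r)\dim M_n .$$

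*Proof.* Passing to an initial submodule and taking direct summands reduces the claim to a quotient of the ring by a monomial ideal. Consider the pairs $(\mu,x_i\mu)$ of monomials outside the ideal, with $\deg\mu=n$. Weight each pair by the exponent of $x_i$ in $x_i\mu$. Each such monomial of degree $n+1$ receives total weight $n+1$. Each of degree $n$ receives at most $n+r$. ∎

**Lemma 4.2.** *Let $A=R/I$, and suppose $c_d(A)=c_{d+1}(A)=a\le d$. Then some form $f$ of degree $a$ divides every form in $I$ of degree at most $d+1$.*

*Proof.* Write the ideal generated by $I_{d+1}$ as $fK$, where $f=\gcd(I_{d+1})$. Choose $L$ attaining $c_d(A)$ and $c_{d+1}(A)$, with $L\nmid f$ and with $R/(K,L)$ of finite length.

By Lemma 2.1, the image of $I_{d+1}$ in $R/(L)$ is generated by the image of $I_d$, and $\dim(R/(fK,L))_n\ge a$ for all $n>d$. For large $n$ this dimension is $\deg f$. Conversely,
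$$a=\dim(R/(fK,L))_{d+1}\ge\dim(R/(f,L))_{d+1}=\deg f .$$
So $\deg f=a$. Finally, if $g\in I_n$ with $n\le d+1$, then $f$ divides both $x^{d+1-n}g$ and $y^{d+1-n}g$, hence $g$. ∎

### Proof of Theorem B

Let $A=R/I$ be level of type $t$ and socle degree $j$. Put $\delta_n=h_n-h_{n-1}$ and $c_n=c_n(A)$.

Let $M$ be the graded dual of $A$, with $M_n=(A_{j-n})^*$. Since $A$ is level, $M$ is generated by $t$ elements of degree zero. Thus
$$h_{j-n}\le t\rho(n).\tag{13}$$
Choose $L$ attaining $c_0,\dots,c_j$, and put
$$\kappa_n=\dim(M/LM)_n=\dim(0:_AL)_{j-n}.$$
Then $\delta_n=c_n-\kappa_{j+1-n}$.

Call $d\in\{1,\dots,j-1\}$ *critical* if $\delta_d\le0\le\delta_{d+1}$ and $\delta_d\ne\delta_{d+1}$. If there is no critical degree, then $h$ has the shape stated in part 1.

Let $d$ be critical and put $e=j-d\ge1$. Since $h_d\le h_{d-1}\le\rho(d-1)$, we have $I_d\ne0$. So $c_d\le d$, and by (1) the sequence $c_n$ is non-increasing for $n\ge d$. Hence
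$$q:=\kappa_{e+1}-\kappa_e=(c_d-c_{d+1})+(\delta_{d+1}-\delta_d)\ge1 .$$
Lemma 4.1, applied to $M/LM$ with $r=2$, gives $\kappa_e\ge q(e+1)$. Therefore
$$c_d\ge c_{d+1}\ge q(e+1)+\delta_{d+1}.\tag{14}$$

**Case $q\ge2$.** Put $b=d-c_d\ge0$. By (14), $c_{d+1}\ge2e+2$ and $d\ge2e+2+b$. By (13) and Lemma 2.3,
$$\frac{te(e+1)}2\ \ge\ h_{d+1}\ \ge\ \sum_{i=0}^{2e+1}(d+2-i)\ \ge\ (e+1)(2e+2b+7).$$
So $(t-4)e\ge4b+14$, and in particular $t\ge5$.

Suppose $t=5$. Then $e\ge14$ and $d\ge30$. Lemma 2.3 gives
$$\rho(d)-\rho(b)\le h_d\le\rho(d-1),$$
so $\rho(b)\ge d+1\ge31$. Hence $b\ge7$, $e\ge42$ and $j>3e>63$.

**Case $q=1$.** Now $c_d=c_{d+1}=:a$ and $\delta_{d+1}=\delta_d+1$. Take $f$ from Lemma 4.2 and put $m_n=\dim(fA)_{j-n}$. Then
$$h_n=\rho(n)-\rho(n-a)+m_{j-n}\qquad(n\le d+1).\tag{15}$$
Since $a\le d$, equations (14) and (15) give
$$m_{e+1}-m_e=a-\delta_d=a+1-\delta_{d+1}\ge e+2 .$$

The sequence $m_n$ is the Hilbert function of the graded dual of $fA$. This dual is a quotient of $M$, so it is generated in degree zero. Lemma 4.1 with $r=3$ gives
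$$2m_e\ge(e+1)(m_{e+1}-m_e)\ge(e+1)(e+2).$$
Thus $m_e\ge\rho(e)$ and $m_{e+1}\ge\rho(e+1)$. One more application of Lemma 4.1 gives $m_{e-1}\ge\rho(e-1)$.

On the other hand, $m_{e+1}=\dim(fA)_{d-1}\le\rho(d-1-a)$. Hence
$$d\ge a+e+2.\tag{16}$$
Combining (13), (15) at $n=d+1$, and $m_{e-1}\ge\rho(e-1)$, we obtain
$$(t-1)e(e+1)\ \ge\ 2\big(\rho(d+1)-\rho(d+1-a)\big)\ =\ a\big(2(d-a)+a+5\big).\tag{17}$$
By (14) and (16), the right side is at least $(e+1)(3e+10)$. So again $t\ge5$.

A critical degree therefore forces $t\ge5$. This proves part 1.

**Proof of part 2.** Suppose $t=5$ and $A$ is not unimodal. Choose $d_0\le d$ with $\delta_{d_0}<0<\delta_{d+1}$ and with $d-d_0$ minimal. The intermediate differences vanish, so both $d_0$ and $d$ are critical. If either has $q\ge2$, we have already shown $j>63$. Assume both have $q=1$.

Then $\delta_{d_0+1}=\delta_{d_0}+1\le0$, so $d_0<d$. Put $e=j-d$ and $a=c_d$. Since $\delta_{d+1}>0$, (14) gives $a\ge e+2$. Applying (16) at $d_0$ gives
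$$d-1\ \ge\ d_0\ \ge\ c_{d_0}+(j-d_0)+2\ \ge\ a+e+3 .$$
Now (17) at $d$ yields
$$4e(e+1)\ge(e+2)(3e+15),\qquad\text{that is,}\qquad e^2-17e-30\ge0 .$$
So $e\ge19$, and $j=d+e\ge a+2e+4\ge3e+6\ge63$. ∎

Weiss's example has $j=63$ and $(h_{42},\dots,h_{45})=(946,945,945,946)$. It corresponds to $d_0=43$, $d=44$, $e=19$ and $a=21$.

## 5. Codimension four and type two

We place algebras of type at most two on many different planes in $\mathbb P^3$ and add their dual generators. Their Hilbert functions then add, up to an error of lower order.

We use Macaulay duality in the following form. A polynomial ring $Q$ acts on $\bigoplus_dQ_d^*$ by $(g\circ F)(p)=F(gp)$. For a nonzero subspace $W\subseteq Q_j^*$, the algebra $Q/\operatorname{Ann}W$ is level of socle degree $j$ and type $\dim W$, and
$$h_d=\dim(Q_{j-d}\circ W).$$
Write $\varepsilon_v$ for evaluation at a vector $v$, in whichever degree is under consideration. Then $g\circ\varepsilon_v=g(v)\varepsilon_v$.

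The following is a special case of results of Iarrobino [Ia, Proposition 4.7 and Theorem 4.8A].

**Lemma 5.1.** *Let $Q$ be a polynomial ring in three variables, and let $N$ be an integer with $0\le N\le2j^2/25$. There are $F,G\in Q_j^*$ such that*
$$\dim\big(Q_{j-d}\circ\langle F,G\rangle\big)=\min\big(\rho(d),\ \rho(j-d)+N\big)\qquad(0\le d\le3j/5).$$

*Proof.* Take $G=\varepsilon_{v_1}+\dots+\varepsilon_{v_N}$. The right side is then an upper bound. Attaining it is an open condition on $(F,v_1,\dots,v_N)$, so it suffices to treat one $d$ at a time.

Put $e=j-d$, and note that $N\le\rho(e)$. Let $F$ be a sum of $\rho(e)$ further evaluations, and take all the vectors general. Each of the two sets of vectors imposes independent conditions on $Q_e$. So $Q_e\circ\langle F,G\rangle$ is the span in $Q_d^*$ of all $\rho(e)+N$ evaluations. For general vectors this span has the stated dimension. ∎

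### Proof of Theorem C

Let $R=k[x,y,z,w]$ and $n=14m$. Fix pairwise non-proportional linear forms $L_1,\dots,L_n$. Define
$$\xi_i=\begin{cases}1/2,&1\le i\le7m,\\ (i-\tfrac12)/n,&7m<i\le8m,\\ 4/7,&8m<i\le n,\end{cases}\qquad\quad N_i=\Big\lfloor(2\xi_i-1)\frac{j^2}2\Big\rfloor .$$
Then $0\le N_i\le j^2/14\le2j^2/25$. Apply Lemma 5.1 to $R/(L_i)$ and $N_i$ to obtain
$$F_i,G_i\in(R/(L_i))_j^*\subseteq R_j^*.$$
Put $F=\sum F_i$ and $G=\sum G_i$, and let
$$M_d=R_{j-d}\circ\langle F,G\rangle,\qquad M^i_d=R_{j-d}\circ\langle F_i,G_i\rangle .$$

**The Hilbert functions add asymptotically.** Clearly $\dim M_d\le\sum_i\dim M_d^i$.

For a lower bound, assume $n-1\le d\le j-n+1$ and put $q_i=\prod_{l\ne i}L_l$. The form $q_i$ kills $F_l$ and $G_l$ for $l\ne i$. So $q_i\circ F=q_i\circ F_i$ and $q_i\circ G=q_i\circ G_i$, and hence $q_i\circ M^i_{d+n-1}\subseteq M_d$. It follows that the image of
$$M_d\longrightarrow\bigoplus_iM^i_{d-n+1},\qquad\mu\longmapsto(q_i\circ\mu)_i,$$
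contains $\bigoplus_i q_i^2\circ M^i_{d+n-1}$.

The kernel of $q_i^2$ on $(R/(L_i))^*_{d+n-1}$ is dual to $(R/(L_i,q_i^2))_{d+n-1}$. Since $L_i\nmid q_i$, it has dimension at most $2(n-1)(d+n)$. Therefore
$$\sum_i\dim M^i_{d+n-1}-2n(n-1)(d+n)\ \le\ \dim M_d\ \le\ \sum_i\dim M^i_d.\tag{18}$$

Evaluations span $R_j^*$. For large $j$ we can therefore enlarge $\langle F,G\rangle$ to a space $W$ of dimension exactly $t$ by adjoining at most $t$ evaluations. The algebra $A=R/\operatorname{Ann}W$ is level of type $t$ and socle degree $j$, and
$$0\le h_d-\dim M_d\le t.$$

Fix $\tau\in[1/2,4/7]$ and let $j\to\infty$. By (18) and Lemma 5.1,
$$\frac{2h_{\lceil\tau j\rceil}}{j^2}\ \longrightarrow\ \phi(\tau):=\sum_{i=1}^n\min\big(\tau^2,\ (1-\tau)^2+2\xi_i-1\big)=n\tau^2-2\sum_{i=1}^n(\tau-\xi_i)_+ .$$

**The limit oscillates.** Away from the points $\xi_i$, the number of indices $i$ with $\xi_i<\tau$ is the integer $\nu$ nearest to $n\tau$. So $\phi'(\tau)=2(n\tau-\nu)$. Since $\phi(1/2)=n/4$,
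$$\phi(\tau)=\frac n4+\frac1n\operatorname{dist}(n\tau,\mathbb Z)^2\qquad(1/2\le\tau\le4/7).$$

Put $\tau_i=\frac12+\frac i{2n}$ for $0\le i\le2m$. Then $\phi(\tau_i)=n/4$ for even $i$, and $\phi(\tau_i)=n/4+1/(4n)$ for odd $i$. For all large $j$, the degrees $d_i=\lceil\tau_ij\rceil$ therefore satisfy the required inequalities.

Finally, $\phi(1/2)>1/4$ gives $h_{d_0}>\rho(d_0)$ for large $j$. So $A$ is not a quotient of a polynomial ring in three variables, and its codimension is exactly four. ∎
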